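\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\proj}{\mathrm{proj}}
\newcommand{\conv}{\mathrm{conv}\,}
\newcommand{\im}{\mathrm{Im}\,}

\title{The Hausdorff measure of visible parts of self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

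\begin{document}
\maketitle

\begin{abstract}
Falconer and Fraser showed that a plane self-similar set has visible parts of dimension 1 if it satisfies the convex open set condition and projects onto intervals. We obtain the sharp conclusion, positive and finite Hausdorff measure, for several classes of self-similar sets. If a plane self-similar set has dimension greater than 1 and a finite rotation group, then almost every visible part has positive and finite length. No separation or projection condition is needed. In $\R^d$ we give conditions under which \emph{every} visible part has positive and finite $(d-1)$-dimensional measure. These cover sets in $\R^3$ whose rotations generate a free group.
\end{abstract}

\section{Introduction}

A distant observer sees only those points of a set that no other point of the set hides. For a fractal one would like to know how much is left to see.

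\begin{defn}
Let $F\subset\R^d$ be compact and let $\theta$ be a unit vector. The \emph{visible part} of $F$ from direction $\theta$ is
\[
V_\theta F=\{x\in F: x+s\theta\notin F\text{ for all }s>0\}.
\]
\end{defn}

Write $\proj_\theta$ for orthogonal projection onto $\theta^\perp$. The sets $F$ and $V_\theta F$ have the same projection. So if $\dim_H F>d-1$, the Marstrand--Mattila theorem \cite{Mat} gives $\cH^{d-1}(V_\theta F)>0$ for almost all $\theta$. The visibility conjecture, which grew out of \cite{JJMO}, predicted that $\dim_H V_\theta F=d-1$ for almost all $\theta$. For general compact sets this is false: in the plane the best almost sure bound is $3/2$, by work of Orponen and Rutar \cite{OR} and Orponen \cite{Orp}. The latter paper lists the problem as open for self-similar sets, even without rotations.

Falconer and Fraser \cite{FF} proved that $\dim_H V_\theta F=\dim_B V_\theta F=1$ for all $\theta$ if $F\subset\R^2$ is self-similar, satisfies the convex open set condition and projects onto an interval in each direction. For finite rotation groups, J\"arvenp\"a\"a, J\"arvenp\"a\"a, Suomala and Wu \cite{JJSW} relaxed these assumptions to weak separation and projections that are countable unions of intervals. In $\R^d$ they showed that, if the projection has interior points and $\dim_H F>d-1$, the visible part has smaller dimension than $F$. D\k{a}browski \cite{Dab} obtained an explicit drop in dimension, in almost all directions, for Ahlfors regular sets.

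These results concern dimension. More is known for fractal percolation in the plane, where almost every visible part has positive and finite length \cite{AJJRS}. This suggests a sharper form of the problem.

\begin{ques}\label{ques}
If $F\subset\R^d$ is self-similar and $\dim_H F>d-1$, is $0<\cH^{d-1}(V_\theta F)<\infty$ for almost all $\theta$?
\end{ques}

We answer this for every plane self-similar set with a finite rotation group, however its pieces overlap, and for many with an infinite one. When the projections have interior points we also prove results for individual directions, in all dimensions, and for non-commuting rotations. We do not settle Question \ref{ques} in general; the cases left open are described at the end of Section 2.

\section{Main results}

Let $S_i(x)=r_iO_ix+a_i$, $1\leq i\leq N$, be an iterated function system (IFS) on $\R^d$, with $0<r_i<1$ and $O_i\in O(d)$, and let $F$ be its attractor. The \emph{rotation group} $G$ is the closure of the group generated by the $O_i$. For a word $u\in\Sigma^l=\{1,\dots,N\}^l$ we write the corresponding composition as $S_u(x)=r_uO_ux+a_u$. The \emph{open set condition} asks for a non-empty open set whose images under the $S_i$ are disjoint subsets of it; convexity is not required.

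An IFS whose maps have a common linear part is \emph{exponentially separated} if there is $b>0$ such that, for infinitely many $l$, all $u,v\in\Sigma^l$ satisfy $a_u=a_v$ or $|a_u-a_v|\geq b^l$. This allows exact overlaps. It holds under the open set condition, and whenever the coefficients are algebraic.

\begin{thm}\label{plane}
Let $F\subset\R^2$ be self-similar with $\dim_H F>1$. Suppose that
\begin{itemize}
\item[(i)] $G$ is finite, or
\item[(ii)] the maps have a common linear part and are exponentially separated.
\end{itemize}
Then $0<\cH^1(V_\theta F)<\infty$ for almost all $\theta$.
\end{thm}

The next theorem deals with a given direction. We write $N_\delta(A)$ for the least number of balls of radius $\delta$ that cover $A$.

\begin{thm}\label{main}
Let $F\subset\R^d$ be self-similar, $d\geq2$, and suppose that $\proj_{g\theta}F$ has non-empty interior for all $g\in G$. Then
\[
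0<\cH^{d-1}(V_\theta F)<\infty
\]
in each of the following cases.
\begin{itemize}
\item[(a)] $d=2$ and $G$ is finite.
\item[(b)] The open set condition holds, the sets $\proj_{g\theta}F$ are convex, and $F\cap\partial(\conv F)$ contains no line segment.
\item[(c)] The open set condition holds and $F$ contains no $(d-1)$-dimensional disc. The $O_i$ have algebraic entries and freely generate a free group in which every non-zero vector has cyclic stabiliser.
\item[(d)] The open set condition holds, $G$ is finite, and $\theta$ lies outside a null set depending only on the IFS.
\end{itemize}
If the open set condition holds, then in all four cases there is $C$ such that
\begin{equation}\label{box}
C^{-1}\delta^{1-d}\leq N_\delta(V_\theta F)\leq C\delta^{1-d}\qquad(0<\delta<1).
\end{equation}
\end{thm}

The condition on stabilisers in (c) is automatic in $SO(3)$. Since a connected plane set projects onto intervals, we also have the following.

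\begin{cor}
Let $F\subset\R^2$ be a connected self-similar set, not contained in a line. Suppose that $G$ is finite, or that the open set condition holds and $F\cap\partial(\conv F)$ contains no segment. Then $0<\cH^1(V_\theta F)<\infty$ for every $\theta$.
\end{cor}

Three cases remain open. Theorem \ref{plane} leaves out infinite rotation groups other than those in (ii). For $d\geq3$ we assume, rather than prove, that projections have interior. Finally, among the sets of \cite{FF}, we obtain no measure bound when $G$ is infinite and $F\cap\partial(\conv F)$ contains a segment.

\section{Proofs}

Following \cite{JJSW}, we study the points that do not project into the interior of the projection. We show that invariant measures on such points have entropy strictly below the critical value, and this gap is what gives finite measure. The gap comes from combining many near overlaps into a long, fine progression, as Fraser, Henderson, Olson and Robinson did for Assouad dimension \cite{FHOR}. The use of balanced pairs from many different block lengths is taken from the proof of the entropy-rate formula in \cite{OAI}.

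Put $k=d-1$ and assume that $0\in F\subset B(0,1)$. The letters $c,C$ denote positive constants that may change. On $\Sigma^l$ the ratio $r_u$ takes polynomially many values. Under the open set condition, a ball of radius $\rho$ meets boundedly many sets $S_uF$ with $r_u$ comparable to $\rho$.

We treat cases (a)--(d) together with `case (ii)', by which we mean Theorem \ref{plane}(ii) when the common orthogonal part $O$ is an irrational rotation. In that case we use Proposition \ref{interval}, which is proved independently below: almost every projection contains an interval.

Let $\pi_m:\R^d\to\R^m$ retain the first $m$ coordinates, and let
\[
\cR=\{R\in O(d):R^{-1}e_d\in G\theta\}.
\]
This set of \emph{frames} is invariant under $G$ on the right and $O(k)$ on the left. The set $\pi_kRF$ is a copy of the projection of $F$ in direction $R^{-1}e_d$. In cases (a)--(d), let $\cB$ be the interior of $\{(R,t):t\in\pi_kRF\}$ in $\cR\times\R^k$. In case (ii), let $\cB=\{(R,t):t\in\mathrm{int}\,\pi_1RF\}$. For $1\leq m\leq k$ put
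\[
E_m=\{(R,t)\in\cR\times\R^m:(R,(t,t'))\notin\cB\text{ for all }t'\in\R^{k-m}\}.
\]
We write $\cB(R)$ and $E_m(R)$ for the fibres over $R$. Since $S_uF\subset F$,
\begin{equation}\label{inv}
(R,t)\in E_m\quad\Longrightarrow\quad\big(RO_u,\;r_u^{-1}(t-\pi_mRa_u)\big)\in E_m .
\end{equation}

\begin{lma}\label{porous}
In cases (a)--(d) every $\cB(R)$ contains a ball of a fixed radius, and there is $c_0>0$ such that
\[
N_\delta\big(E_m(R)\cap\pi_mRF\big)\leq C\delta^{-(m-c_0)}\qquad(0<\delta<1).
\]
In case (ii) this bound holds for almost all $R$, with $C$ depending on $R$.
\end{lma}

\begin{proof}
In cases (a)--(d) the closed sets $\{R:B\subset\pi_kRF\}$, with $B$ a rational ball, cover $\cR$. By Baire's theorem $\cB\neq\emptyset$. The set of $R$ with $\cB(R)\neq\emptyset$ is open and $O(k)$-invariant, and it contains $R$ whenever it contains some $RO_u$. The $O_u$ are dense in $G$, so this set is all of $\cR$. Compactness gives a fixed radius.

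Hence, near each $\pi_mRS_uF$, there is a ball of radius $cr_u$ that misses $E_m(R)$. The set in the lemma is therefore uniformly porous, and the bound follows. In case (ii) the ergodic theorem provides such holes, for almost all $R$, at all words whose length lies in a set of fixed positive density. This gives the bound in the same way.
\end{proof}

Let $T(\omega,R)=(\sigma\omega,RO_{\omega_1})$ on $\{1,\dots,N\}^{\mathbb Z}\times\cR$, where $\sigma$ is the shift. Write $\omega|l=\omega_1\cdots\omega_l$ and $x(\omega)=\lim_l a_{\omega|l}$. By (\ref{inv}) the sets
\[
X_m=\{(\omega,R):(R,\pi_mRx(\omega))\in E_m\}
\]
are forward invariant, and in cases (a)--(d) they are closed. For a $T$-invariant probability measure $\nu$, let $h$ be the entropy of its marginal on sequences and let $\chi=-\int\log r_{\omega_1}\,d\nu$. Let $\cF_i$ be the $\sigma$-algebra generated by $R$ and $(\omega_j)_{j\leq i}$.

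\begin{lma}\label{past}
$H(\omega|l\mid\cF_0)=lh$ for every $l$.
\end{lma}

\begin{proof}
Let $\kappa(\omega)$ be the conditional law of $R$ given $\omega$, so that $\kappa(\sigma\omega)=\kappa(\omega)O_{\omega_1}$. Approximate $\kappa$, in mean Wasserstein distance, by a function $\kappa'$ of $(\omega_j)_{j\leq n}$. Right multiplication is an isometry, so $\kappa'(\sigma^{-n}\omega)O_{\omega_{1-n}}\cdots O_{\omega_0}$ approximates $\kappa(\omega)$ equally well. It depends only on $(\omega_j)_{j\leq0}$, and therefore so does $\kappa$. Thus, given the past, $R$ is independent of the future.
\end{proof}

\begin{lma}\label{flat}
Let $\nu$ be ergodic with $h\geq k\chi$. In case (b), $\nu$ is not carried by $X_k$. In case (c), the conditional law of $x(\omega)$ given $\cF_0$ is almost surely not carried by a hyperplane.
\end{lma}

\begin{proof}
Take $K=F\cap\partial(\conv F)$ and $j=1$ in case (b), and $K=F$ and $j=k$ in case (c). Then $K\cap S_uF\subset S_uK$ for all $u$, and $K$ contains no $j$-dimensional disc. There is $c>0$ such that each $j$-disc of radius $\rho\leq1$ has a point at distance at least $c\rho$ from $K$. Otherwise, rescaling and using the open set condition, we could cover a $j$-disc by finitely many similar copies of $K$, contrary to Baire's theorem. By porosity, the part of $K$ within $\delta$ of any $j$-plane can be covered by $C\delta^{-(j-c)}$ balls of radius $\delta$.

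In case (b), $\cB(R)$ is the interior of the convex set $\pi_kRF$, whose boundary is covered by $C\delta^{1-k}$ balls of radius $\delta$. Points of $F$ above this boundary lie in $K$. In case (c), the event that the conditional law lies in a hyperplane is forward invariant, so it has probability 0 or 1.

In either case, then, if the lemma fails the conditional law is almost surely carried by a set $Z$ with $N_\delta(Z)\leq C\delta^{-(k-c)}$. Given $r_{\omega|l}$, this leaves at most $Cr_{\omega|l}^{-(k-c)}$ choices for $\omega|l$. Lemma \ref{past} gives $h\leq(k-c)\chi$, a contradiction.
\end{proof}

Exact overlaps are dealt with as follows. Each point of $F$ has a lexicographically least coding. Let $\cW_l(R)$ be the set of words of length $l$ that begin the least coding of a point visible from direction $R^{-1}e_d$. If $uv\in\cW_{l+l'}(R)$ with $v\in\Sigma^{l'}$, then $v\in\cW_{l'}(RO_u)$. Distinct words $v\in\cW_l(R)$ with the same linear part have distinct $\pi_kRa_v$, since otherwise one word would hide or duplicate the other.

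We call an ergodic measure $\nu$ \emph{admissible} if, almost surely and for all $l$:
\begin{itemize}
\item in case (a), $\omega|l\in\cW_l(R)$;
\item in case (ii), $\omega|l$ is the least word that defines $S_{\omega|l}$.
\end{itemize}
There is no restriction in the other cases. In case (ii) the law of $R$ is necessarily uniform on a circle.

In the next three lemmas we exclude case (b), and we fix an admissible $\nu$ that is carried by $X_m$ and has $h\geq k\chi$. For an affine map $\Delta$ we put $\|\Delta\|=\sup_{|x|\leq1}|\Delta x|$.

\begin{lma}\label{sep}
In cases (c), (d) and (ii) there is $C_0$ such that the following holds for infinitely many $l$, with probability tending to 1. For each $v\in\Sigma^l$, at most $Cl\,r_v^{-(k-m)}$ words $v'\in\Sigma^l$ of positive probability satisfy
\begin{equation}\label{close}
r_{v'}=r_v,\qquad\|\pi_mR(S_{v'}-S_v)\|\leq2^{-C_0l}.
\end{equation}
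\end{lma}

\begin{proof}
In case (ii), distinct words of positive probability have $|a_v-a_{v'}|\geq b^l$. The probability that two of them have projections within $2^{1-C_0l}$ is at most $CN^{2l}b^{-l}2^{-C_0l}$, which tends to 0 for large $C_0$.

In case (c), (\ref{close}) shows that $O_vO_{v'}^{-1}$ moves the unit vector $R^{-1}e_1$ by at most $r_v^{-1}2^{-C_0l}$. Stack the matrices $O_vO_{v'}^{-1}-I$ over all such $v'$. Every $d\times d$ minor is $O(r_v^{-1}2^{-C_0l})$. It also lies in a fixed number field and has height $e^{O(l)}$, so it vanishes if $C_0$ is large. These matrices therefore share a fixed vector, and so lie in a cyclic subgroup of the free group. Their word length is at most $2l$, so there are at most $4l+1$ of them.

In case (d) put $j=k-m$, and suppose that more than $Cr_v^{-j}$ words satisfy (\ref{close}). By the open set condition, the vectors $a_{v'}-a_v$ do not all lie within $r_v$ of a $j$-dimensional subspace. So we can choose $j+1$ of them, each at distance at least $r_v$ from the span of its predecessors. They lie within $2^{-C_0l}$ of $\ker\pi_mR$, which has dimension $j+1<d$ and contains some $g\theta$. Hence $g\theta$ lies within $Cr_v^{-d}2^{-C_0l}$ of their span. There are at most $CN^{dl}$ such spans. For large $C_0$, the Borel--Cantelli lemma shows that for almost all $\theta$ this happens for only finitely many $l$. This defines the null set in (d).
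\end{proof}

In case (a) we use instead the finite-law pair bound of \cite[Section 3]{OAI}. Let $\lambda$ be a probability measure on $\R$ with finite support $Z$. Let $c_n(\lambda)$ be the greatest mass of a symmetric measure on $\{(x,y):2^{-n}\leq|x-y|<2^{1-n}\}$ whose marginals are at most $\lambda$. Then for each integer $p\geq1$ there is $C_p$, independent of $\lambda$ and $\rho>0$, such that
\begin{equation}\label{pairbound}
p\big(H(\lambda)-H_\rho(\lambda)\big)\leq\log\#(pZ)+C_p\sum_{2^{-n}\leq2\rho}c_n(\lambda).
\end{equation}
Here $H_\rho$ is entropy with respect to the grid of mesh $\rho$, and $pZ$ is the $p$-fold sumset.

The next lemma turns excess entropy into many pairs of words whose projections almost coincide.

\begin{lma}\label{pairs}
There are $c_1,C_1>0$ with the following property. Given $A\geq1$ and $0<\eta<1$, there are arbitrarily large $l$, a number $D$, and $\cF_0$-measurable symmetric weights $W_n(u,u')\geq0$, for $A\leq n\leq D$ and $u,u'\in\Sigma^l$, such that
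\[
\sum_{u'}W_n(u,u')\leq\nu(\omega|l=u\mid\cF_0),\qquad\E\sum_{n,u,u'}W_n(u,u')\geq c_1l.
\]
If $W_n(u,u')>0$ then $r_u=r_{u'}$, $\|O_u-O_{u'}\|\leq\eta$, and $\tau=\pi_mR(a_{u'}-a_u)$ satisfies
\begin{equation}\label{switch}
c_1\leq\frac{|\tau|}{2^{-n}r_u}\leq C_1,\qquad|\pi_mR(S_{u'}-S_u)z-\tau|\leq\eta|\tau|\quad(z\in F).
\end{equation}
Except in case (a), we may take $D\leq C_1l$.
\end{lma}

\begin{proof}
Write $v=\omega|l$. Throughout, probabilities $p(\cdot)$ and entropies are conditional on $\cF_0$. The point $\pi_mRa_v$ lies within $r_v$ of $E_m(R)\cap\pi_mRF$. So, by Lemma \ref{porous}, for fixed $A$,
\begin{equation}\label{coarse}
H\big(r_v,\ \pi_mRa_v/r_v\text{ to accuracy }2^{-A}\big)\leq(m-c_0)\chi l+o(l).
\end{equation}

\emph{Case (a).} Cut $v$ into pieces of a fixed length $l_0$ and condition on their linear parts, as in \cite{GSSY,OAI}. This costs $O(l\log l_0/l_0)$ in entropy, which is less than $c_0\chi l/4$ for large $l_0$. Let $\lambda$ be the resulting law of $\pi_1Ra_v/r_v$. By admissibility this quantity determines $v$. Lemma \ref{past} and (\ref{coarse}) then give
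\[
\E\big(H(\lambda)-H_\rho(\lambda)\big)\geq c_0\chi l/2,\qquad\rho=2^{-A-1},
\]
for large $l$. An element of $pZ$ is determined by a multiset of $p$ pieces in each position, so $\log\#(pZ)\leq N^{l_0}l\log(p+1)$. Taking $p$ large in (\ref{pairbound}) yields $\E\sum_{n\geq A}c_n(\lambda)\geq c_1l$. Let the $W_n$ be the maximising symmetric measures, weighted by the probabilities of the conditions. Only finitely many $n$ occur, because $\cR$ is finite. Paired words have the same linear part, so (\ref{switch}) holds.

\emph{Case (c).} Call $v$ \emph{good} if the law of $x(\sigma^l\omega)$ given $\cF_l$ assigns mass at least $\varrho$ to $\{|\Delta|\geq\varrho\|\Delta\|\}$ for every affine $\Delta:\R^d\to\R^m$. By Lemma \ref{flat} and stationarity, we can fix $\varrho>0$ so that $v$ fails to be good with probability less than $c_0\chi/(4\log N)$. Choose $L$ so that $r_w\leq\eta\varrho/4$ for all $w\in\Sigma^L$.

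Let $\cQ_n$ be the partition of $\Sigma^l$ that records:
\begin{itemize}
\item the ratio $r_v$, and the dyadic cube of side $2^{-n}$ containing the affine map $r_v^{-1}\pi_mRS_v$;
\item whether $v$ is good, and $O_v$ to accuracy $\eta$;
\item the law $p(\cdot\mid v)$ of the next $L$ letters, to accuracy $\varrho/2$ in $\ell^1$.
\end{itemize}
The last two items have boundedly many values. By (\ref{coarse}), $H(\cQ_A)\leq(m-c_0)\chi l+o(l)$. By Lemma \ref{sep}, $H(v\mid\cQ_D)\leq(k-m)\chi l+o(l)$ for $D=(C_0+1)l$ and suitable $l$. Since $H(v)\geq k\chi l$, the good cells contribute at least $c_0\chi l/2$ to $H(\cQ_D\mid\cQ_A)$.

Draw $v'$ independently of $v$ from the same cell of $\cQ_n$, and put $\Delta=\pi_mR(S_{v'}-S_v)$. For an integer $j$, let $P_n$ be the probability that the cell is good and $\|\Delta\|\geq2^{-n-j}r_v$. If this inequality has probability $P$ within a cell, then all but $P$ of that cell's mass lies in boundedly many cells of $\cQ_{n+j}$. So the good cells contribute at most $C+CjP_n$ to $H(\cQ_{n+j}\mid\cQ_n)$. Summing over $n=A,A+j,\dots$ gives
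\[
c_0\chi l/2\leq C(1+D/j)+Cj\sum_nP_n .
\]
For a large fixed $j$ we obtain $\sum_nP_n\geq cl$.

For $v,v'$ in the same good cell $Q\in\cQ_n$ with $\|\Delta\|\geq2^{-n-j}r_v$, and for $w\in\Sigma^L$ with $|\Delta a_w|\geq\varrho\|\Delta\|/2$, put
\[
W_n(vw,v'w)=\frac{p(v)p(v')}{p(Q)}\min\{p(w\mid v),\,p(w\mid v')\}.
\]
All other weights are zero. These weights are symmetric and obey the marginal bound. By goodness, the minima sum over $w$ to at least $\varrho/2$, so the expected total weight is at least $cl$. We have $\tau=\Delta a_w$, which is comparable to $2^{-n}r_v$, and $|\Delta S_wz-\tau|\leq r_w\|\Delta\|\leq\eta|\tau|$ for $z\in F$. To get (\ref{switch}), replace the index $n$ by $n-\lfloor\log_2(1/r_w)\rfloor$, having started from a larger $A$. The constants do not depend on $A$ or $\eta$.

\emph{Cases (d) and (ii).} Argue as in (c), but let $\cQ_n$ record $O_v$ exactly. Then $\Delta$ is constant, so we may take $L=0$ and call every word good.
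\end{proof}

Let $Y_\epsilon$ be the set of $(\omega,R)$ for which there is a unit vector $e\in\R^m$ such that
\[
\mathrm{dist}\big((R,\pi_mRx(\omega)+se),E_m\big)\leq\epsilon\qquad\text{for all }|s|\leq1/\epsilon .
\]
In case (ii) the distance is measured within the fibre over $R$.

\begin{lma}\label{progression}
$\nu(Y_\epsilon)>0$ for all $\epsilon>0$. Except in case (a), $\inf_\epsilon\nu(Y_\epsilon)>0$.
\end{lma}

\begin{proof}
Let $M$ be an integer of size $C\epsilon^{-2}$ with $C$ large, and let $\eta=c\epsilon/M$ with $c$ small. Partition the unit sphere of $\R^m$ into $J$ sets $\cC$ of diameter at most $\eta$, in such a way that $-\cC$ belongs to the partition whenever $\cC$ does. Let $K$ be large compared with $JM$. Apply Lemma \ref{pairs} $K$ times to get parameters $(A_g,l_g,D_g)$, $1\leq g\leq K$, with $A_1$ large and
\begin{equation}\label{gens}
A_{g+1}>D_g+l_g\log_2(1/r_{\min})+1 .
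\end{equation}

For a very large $n_*$ and each $g$, cut the positions $1,\dots,n_*$ into consecutive blocks of length $l_g$. Let $B=(i,i+l_g]$ be such a block, containing the word $u$. For an integer $t$ put $n=t-\lfloor\log_2(1/r_{\omega|i+l_g})\rfloor$ and
\[
X(B,t,\cC)=\frac1{\nu(u\mid\cF_i)}\sum_{u':\ \tau/|\tau|\in\cC}W_n(u,u'),
\]
using the weights of the $g$th family at the point $T^i(\omega,R)$. This is zero unless $A_g\leq n\leq D_g$, and $\sum_\cC X(B,t,\cC)\leq1$. Only $t$ with $0\leq t\leq Cn_*$ occur. Put $Z(t,\cC)=\sum_BX(B,t,\cC)$, summing over the blocks of all $K$ families. Then
\[
\Xi:=\E\sum_{t,\cC}Z(t,\cC)\geq\frac{c_1Kn_*}2,\qquad\sum_\cC Z(t,\cC)\leq Z_*:=\sum_g\Big(1+\frac{CD_g}{l_g}\Big).
\]

Exchanging $u$ and $u'$ preserves $r_u$ and reverses $\tau$. So $X(B,t,\cC)-X(B,t,-\cC)$ has conditional mean zero given $\cF_i$. By (\ref{gens}), two blocks that contribute to the same $t$ are disjoint. These differences are therefore orthogonal, and
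\[
\E\big(Z(t,\cC)-Z(t,-\cC)\big)^2\leq\E\big(Z(t,\cC)+Z(t,-\cC)\big).
\]
By Cauchy--Schwarz, $\E\sum_{t,\cC}|Z(t,\cC)-Z(t,-\cC)|\leq(CJn_*\Xi)^{1/2}\leq\Xi$. Hence
\[
\E\sum_{t,\cC}\min\{Z(t,\cC),Z(t,-\cC)\}\geq\Xi/2 .
\]
Terms smaller than $M$ contribute at most $CJMn_*\leq\Xi/4$. Call $t$ \emph{rich} if the minimum is at least $M$ for some $\cC$. The expected number of rich $t$ is then at least $cKn_*/Z_*$.

For rich $t$ there are $M$ disjoint blocks, each admitting a replacement $u\mapsto u'$ as in Lemma \ref{pairs} with $\tau/|\tau|\in\cC$. The same is true for $-\cC$. Let $i$ be least with $r_{\omega|i}\leq C2^{-t}/\epsilon$, and put $U=\omega|i$ and $z=x(\sigma^i\omega)$. Since $A_1$ is large, all these blocks lie in $U$.

Let $U'$ be obtained from $U$ by making some of the replacements belonging to one of $\pm\cC$. Then $r_{U'}=r_U$ and $\|O_{U'}-O_U\|\leq M\eta$, with $O_{U'}=O_U$ in case (ii). By (\ref{inv}),
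\begin{equation}\label{moved}
\big(RO_{U'},\ \pi_mRO_{U'}z-r_U^{-1}\pi_mR(S_{U'}-S_U)z\big)\in E_m .
\end{equation}
Make the replacements from right to left. At each stage the prefix is unchanged, and the suffix maps $z$ into $F$. So by (\ref{switch}), $r_U^{-1}\pi_mR(S_{U'}-S_U)z$ is a sum of one vector for each replacement. Each has length between $c\epsilon$ and $\epsilon/4$, and direction within $O(\eta)$ of a fixed $e\in\cC$, or of $-e$.

Using $0,1,\dots,M$ replacements of each sign in (\ref{moved}), we find that $T^i(\omega,R)\in Y_\epsilon$. The map $t\mapsto i$ is boundedly many to one and $i\leq Cn_*$. By invariance $\nu(Y_\epsilon)\geq cK/Z_*$, with $c$ independent of $\epsilon$. Except in case (a) we have $Z_*\leq CK$.
\end{proof}

\begin{prop}\label{gap}
Every admissible measure carried by $X_k$ has $h<k\chi$.
\end{prop}

\begin{proof}
Case (b) is in Lemma \ref{flat}. In case (a), Lemma \ref{porous} shows that $Y_\epsilon$ is empty for small $\epsilon$, so Lemma \ref{progression} applies.

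In the other cases, suppose that some $X_m$ carries an admissible $\nu$ with $h\geq k\chi$, and take $m$ least. By Lemma \ref{progression} and compactness, with positive probability $E_m(R)$ contains a whole line through $\pi_mRx(\omega)$. This event is forward invariant by (\ref{inv}), so it has probability 1. If $m=1$, this says that $\cB(R)$ is almost surely empty, which is false.

If $m>1$, rotate the line onto the $m$th axis by some $Q\in O(m)$. Then $(\omega,QR)\in X_{m-1}$. So the marginal of $\nu$ on sequences lifts to a measure on the compact, forward invariant set $X_{m-1}$. Averaging along orbits and taking an ergodic component, we get an ergodic measure on $X_{m-1}$ with the same marginal, and hence the same $h$ and $\chi$. This contradicts the choice of $m$.
\end{proof}

We now return to counting. Say that $(\omega,R)$ is \emph{$q$-covered} if $B(\pi_kRx(\omega),1/q)\subset\pi_kRF$. Consider the least codings $\omega$ of points visible from $R^{-1}e_d$ for which $T^i(\omega,R)$ is $q$-covered for fewer than $n/q$ indices $0\leq i<n$. Let $\cW_n^q(R)$ be the set of their initial words $\omega|n$. Fix $R_0\in\cR$ with $R_0\theta=e_d$.

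\begin{lma}\label{count}
In cases (a)--(d) there is $q$ such that
\[
\sum_{u\in\cW_n^q(R)}r_u^k\leq e^{-n/q}\qquad(n\geq q,\ R\in\cR).
\]
In case (ii) this holds for $R=R_0$, for almost all $\theta$.
\end{lma}

\begin{proof}
Suppose that it fails for each $q$, at $n=n_q$ and $R=R_q$. For each $u\in\cW_n^q(R)$ choose a coding $\omega^u$ as in the definition, extended arbitrarily to the left. Let $p_u$ be proportional to $r_u^k$, and put
\[
\nu_q=\sum_up_u\,\frac1n\sum_{i<n}\delta_{T^i(\omega^u,R)} .
\]
Then $H(p)+k\sum_up_u\log r_u=\log\sum_ur_u^k\geq-n/q$. By the usual proof of the variational principle \cite[Theorem 9.10]{Wal}, any weak limit $\nu$ is invariant and has $h\geq k\chi$. The word conditions for admissibility are closed, so $\nu$ satisfies them.

In cases (a)--(d), each point outside $X_k$ has a neighbourhood that is $q$-covered for all large $q$. Thus $\nu(X_k)=1$.

In case (ii), for a closed rational interval $I$ let $\cR_I=\{R:I\subset\pi_1RF\}$, a closed set. Choose $\theta$ so that the orbit $R_0O^i$ visits each set $U\setminus\cR_I$ with frequency equal to its measure, where $U$ ranges over finite unions of rational open arcs. Let $I'$ be an open interval with closure in the interior of $I$. Then the open set $\{R\in U,\ \pi_1Rx(\omega)\in I'\}$ has $\nu$-measure at most that of $U\setminus\cR_I$. Letting $U$ decrease to $\cR_I$, we again get $\nu(X_k)=1$.

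Some ergodic component of $\nu$ now contradicts Proposition \ref{gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The lower bounds hold because the projection has interior points. Take $q$ from Lemma \ref{count}. Let $V(j)$ be the Borel set of $y\in V_\theta F$ for which
\[
\proj_\theta\big(F\cap B(y,2^{1-j})\big)\supset B\big(\proj_\theta y,2^{-j-1}/q\big),
\]
the balls being closed. Suppose that $y,y'\in V(j)$ have projections within $2^{-j-1}/q$ of each other. Since both are visible, neither is more than $2^{1-j}$ below the other. Therefore
\begin{equation}\label{layer}
N_{2^{-j}}(V(j))\leq C2^{kj}.
\end{equation}
If $y=x(\omega)$ is visible and $T^i(\omega,R_0)$ is $q$-covered, then $y\in V(j)$ for the $j$ with $2^{-j-1}<r_{\omega|i}\leq2^{-j}$.

By Lemma \ref{count}, the points whose least coding begins with a word of $\cW_n^q(R_0)$ for infinitely many $n$ form an $\cH^k$-null set. Every other visible point belongs to the Borel set $V^*$ of points that lie in $V(j)$ for a set of $j$ of lower density at least $c$.

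Suppose that $\cH^k(V^*)>M$. By the standard theorems on subsets of finite measure and on upper densities \cite[Chapters 6 and 8]{Mat}, there is a compact $K\subset V^*$ with $M<\cH^k(K)<\infty$ and $\cH^k(K\cap B(x,\rho))\leq C\rho^k$ for all $x$ and all small $\rho$. Here $C$ depends only on $k$. By (\ref{layer}), $\cH^k(K\cap V(j))\leq C$ for large $j$. Averaging over $j$ and applying Fatou's lemma gives $cM\leq C$. Hence $\cH^k(V_\theta F)<\infty$.

Now assume the open set condition. Stop the least coding of each visible point when its ratio first falls below $\delta$, and split the resulting word just after its last $q$-covered time, if there is one. By (\ref{layer}), there are at most $C2^{kj}$ first parts with ratio comparable to $2^{-j}$. The second part has no $q$-covered time, has ratio comparable to $2^j\delta$, and has length at least $c\log(1/(2^j\delta))-C$. By Lemma \ref{count} there are at most $C(2^j\delta)^{-k+c}$ choices for it. Summing over $j$ with $2^j\delta\leq C$ gives (\ref{box}).
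\end{proof}

It remains to find intervals in the projections. The argument combines Shmerkin's $L^q$ theorem with cancellation in the manner of Dolgopyat \cite{Dol} and a count of Erd\H{o}s--Kahane type, see \cite{PSS}.

\begin{prop}\label{interval}
Let $F\subset\R^2$ be self-similar with $\dim_H F>1$. If $G$ is finite or the maps have a common linear part, then $\proj_\theta F$ contains an interval for almost all $\theta$.
\end{prop}

\begin{proof}
\emph{Reduction.} For some $s>1$ and small $\delta$ there are $\delta^{-s}$ disjoint sets $S_uF$ with $r_u$ comparable to $\delta$. Keep those with the most common linear part and pass to an iterate. Identifying $\R^2$ with $\mathbb C$, we obtain a strongly separated system $z\mapsto\lambda z+b_j$, $1\leq j\leq N$, with attractor in $F$. Here $r=|\lambda|$ satisfies $\beta:=Nr>1$, and either $\lambda>0$ or $\arg\lambda\notin\pi\mathbb Q$. Let $\mu$ be its self-similar measure with equal weights.

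By \cite[Theorems 6.2 and 8.2 and Lemma 1.7]{Shm}, for each $\epsilon>0$ the projection of $\mu$ gives mass at most $C_\epsilon\rho^{1-\epsilon}$ to every interval of length $\rho$. If $\arg\lambda\notin\pi\mathbb Q$, this holds uniformly in all directions. If $\lambda>0$, it holds whenever the projected system has exponential separation without exact overlaps, which is so for almost all directions. After discarding a set of arbitrarily small measure, we may therefore work with a set $\Theta$ of directions, invariant under rotation by $\arg\lambda$, on which the $C_\epsilon$ are uniform.

Put $p_\gamma(x+iy)=x+\gamma y$. We consider slopes $\gamma\in[-1,1]$ coming from $\Theta$; the other directions are handled by a quarter turn. Index words downwards, $w=w_n\cdots w_1$, and put $z_j(w)=\sum_{i\leq j}\lambda^{-i}b_{w_i}$. The mass bound gives:
\begin{itemize}
\item[$(*)$] at most $C_\epsilon\beta^le^{\epsilon l}$ choices of $w_{j+l}\cdots w_{j+1}$ put $p_\gamma(z_{j+l}-z_j)$ in a given interval of length $Cr^{-j}$.
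\end{itemize}

Fix $\psi$ with $\hat\psi\in C_c^\infty(0,\infty)$ and $\hat\psi=1$ on $[r/4,4/r]$. For all real $\gamma$ and $t$ define
\[
U_n(\gamma,t)=r^{-n}\int\psi\big(t-p_\gamma(\lambda^{-n}x)\big)\,d\mu(x),
\]
so that
\begin{equation}\label{rec}
U_n(\gamma,t)=\beta^{-1}\sum_{j=1}^NU_{n-1}\big(\gamma,t-p_\gamma(\lambda^{-n}b_j)\big).
\end{equation}
Call a slope \emph{bad} if $|U_n(\gamma,t)|>e^{-\epsilon n}$ for some $t$. We show that, for small $\epsilon$, the bad slopes have measure exponentially small in $n$. By Borel--Cantelli, the Littlewood--Paley pieces of almost every projection of $\mu$ then decay exponentially in the supremum norm. The projection thus has a continuous density, and the proposition follows.

Fix $\alpha>0$ with $N^{2\alpha}r^{1-\alpha}<1$. Further constants are chosen in this order: $\zeta$ small, $l_1$ large, $l$ a large multiple of $l_1$, $\eta$ small, $\epsilon$ small.

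\emph{A random descent.} At level $j$ measure distance by $|t-t'|+r^{-j}|\gamma-\gamma'|$. Call a point \emph{steady} if $|U_j|$ is at most $2(1+d)^4$ times larger at each point at distance $d$ from it, for all $d$. Since $U_j$ is bounded, from a point that is not steady we can \emph{jump} some distance $d_j$ to a steady point, multiplying $|U_j|$ by a factor $g_j\geq2(1+d_j)^4$. Fix one such jump for each point. If there is no jump, put $g_j=1$ and $d_j=0$.

Start at level $n$ from $(\gamma,t)$ with $\gamma$ bad and $|U_n(\gamma,t)|>e^{-\epsilon n}$. At each level $j\geq1$, jump if necessary. Then pass to one of the terms in (\ref{rec}), with probability proportional to its modulus. Let $\kappa_j\leq1$ be the modulus of that sum divided by the sum of the moduli. The descent is determined by the chosen word $w$.

Write the second coordinate at level $j$ as $p_\gamma z_j(w)+s$, using the current slope. The pair $(\gamma,s)$ changes only at jumps, and then by at most $(r^jd_j,Cd_j)$. Let $s_*$ be the initial value of $s$ and put $\Gamma=\prod_jg_j/\kappa_j$. Then $(1+\sum d_j)^4\leq\Gamma$, so the final value of $|U_0|$ is at most $C\Gamma^{1/2}(1+|s_*|)^{-2}$. The product of the transition probabilities telescopes, giving
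\[
\mathbb P(w)=\beta^{-n}\Gamma^{-1}\frac{|U_0|}{|U_n(\gamma,t)|}\leq C\beta^{-n}e^{\epsilon n}\,\Gamma^{-1/2}(1+|s_*|)^{-2}.
\]
By $(*)$, $\E\big[\Gamma^{1/2}(1+|s_*|)^{1/2}\big]\leq Ce^{2\epsilon n}$. So, with probability tending to 1,
\begin{equation}\label{typ}
\Gamma(1+|s_*|)\leq e^{5\epsilon n}.
\end{equation}

Divide the levels into blocks $(j,j+l_1]$ with $l_1\mid j$. Call the passage through such a block \emph{clean} if:
\begin{itemize}
\item $\kappa_i\geq1-\eta$ throughout the block;
\item no jump occurs at levels $j,\dots,j+l_1-1$;
\item its letters have conditional probability at least $\zeta N^{-l_1}/4$.
\end{itemize}
By (\ref{typ}) the first two conditions fail in $O(\epsilon n/\eta)$ blocks. By Markov's inequality, with probability at least $3/4$ the third fails in at most $\zeta n/l_1$ blocks. Let $\cT$ be the set of words satisfying this and (\ref{typ}). The bound on $\mathbb P(w)$ gives $\#\cT\geq\beta^ne^{-2\epsilon n}$.

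View $\cT$ as a tree, read from the top. For $j\geq5\epsilon n/\log(1/r)$, (\ref{typ}) confines $p_\gamma(z_n-z_j)$ to an interval of length $Cr^{-j}$, where $\gamma$ is the initial slope. By $(*)$ each node at level $j+l_1$ then has at most $\beta^{(1+\zeta/4)l_1}$ children at level $j$. Call a clean passage at such a level \emph{useful} if another clean passage of the tree leaves the same node, and the difference $y$ of their contributions to $z_n$ satisfies $|\im y|\geq Kr^{-j}$. Here $K$ is a large constant depending only on $\psi$ and the IFS.

By strong separation, a node with a clean passage that is not useful has at most $K'$ clean passages, with $K'$ independent of $l_1$. So the number of words having more than $\zeta n/l_1$ such passages is at most
\[
(2K')^{n/l_1}\beta^{(1+\zeta/4)n-\zeta n}N^{C\epsilon n+l_1}<\tfrac12\#\cT .
\]
Remove them. For each bad slope there remain at least $\beta^ne^{-3\epsilon n}$ words, each useful in all but $3\zeta n/l_1$ blocks.

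\emph{A useful block determines the slope.} Fix the suffix $w_{n'}\cdots w_1$, where $n'=\lfloor(1-\alpha)n\rfloor$. A \emph{cell} at level $j$ is a rectangle of size $r^j\times\eta$ in the $(\gamma,s)$-plane. Consider all descents with this suffix that reach a given cell at level $j$ by a useful passage with a given $y$. Let $(\gamma_0,s_0)$ be the state of one of them. With $\gamma=\gamma_0+r^j\phi$, put
\[
f(\phi)=U_j(\gamma,p_\gamma z_j+s_0),\qquad g(\phi)=U_j(\gamma,p_\gamma(z_j+y)+s_0),
\]
and $\Phi=g\bar f/|g(0)f(0)|$.

The frequencies of $f$ lie in $(\mathrm{supp}\,\hat\psi)\cdot[-C,C]$, and those of $g$ in $(\mathrm{supp}\,\hat\psi)\cdot(r^j\im y+[-C,C])$. Since $K\leq r^j|\im y|\leq Cr^{-l_1}$, the frequencies of $\Phi$ lie in a fixed compact subset of one open half-line. Both points are steady, so $|\Phi(\phi)|\leq C(1+|\phi|)^8$, while $|\Phi(0)|=1$. Such functions form a compact family of entire functions, and none is real on $\R$, because a real function has symmetric spectrum. Hence $\im\Phi$ has a bounded number of zeros near $[-1,1]$. Moreover, as $\eta\to0$, the set $\{\phi\in[-1,1]:|\im\Phi|\leq C\sqrt\eta\}$ is covered by a bounded number of intervals of length $r^l$. These bounds depend on $l_1$ and $\zeta$ but not on $l$.

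In one step of a descent, $\kappa_i$ is the mean cosine of the angle between a term of (\ref{rec}) and the sum. So a clean passage changes the argument of $U$ by $O(\sqrt\eta)$, and the two clean passages end with arguments that agree to $O(\sqrt\eta)$. By steadiness and Bernstein's inequality, replacing $s$ by $s_0$ alters the normalised values by $O(\eta)$. Thus every descent under consideration has $|\im\Phi(\phi)|\leq C\sqrt\eta$. There are at most $N^{l_1}$ choices of $y$. Consequently, if there is no jump at levels $j,\dots,j+l-1$, a cell at level $j$ leads to at most $C_2$ cells at level $j+l$, with $C_2$ independent of $l$.

\emph{Counting.} Specify the useful blocks, the jump levels, and the numbers $\lfloor\log_2(1+d_j)\rfloor$. By (\ref{typ}) there are at most $e^{\zeta n}$ possibilities. There are $O(e^{C\epsilon n})$ possible cells at level 0. Work upwards, advancing $l$ levels at cost $C_2$ whenever the last paragraph applies. Otherwise advance one block at cost $2r^{-l_1}$, with an extra factor $C(1+d_j)^2/\eta$ for each jump. The second alternative is needed at most $3\zeta n/l_1+O(\epsilon ln+l)$ times. We arrive at no more than $e^{C\zeta n}$ cells at level $n'$, with $C$ depending only on the IFS. The remaining jumps move the slope by at most $r^{n'}e^{5\epsilon n}$. So each suffix occurs only for bad slopes in a set of measure at most $r^{n'}e^{C\zeta n}$.

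Finally, suppose that two words of $\cT$ have the same suffix. The difference $y$ of their prefixes has $|y|\geq cr^{-n'}$ and $|p_\gamma y|\leq2e^{5\epsilon n}$. This confines $\gamma$ to a set of measure at most $CN^{2\alpha n}r^{n'}e^{5\epsilon n}$, which is exponentially small. Every other bad slope has at least $\beta^ne^{-3\epsilon n}$ distinct suffixes. By double counting, these slopes have measure at most
\[
\frac{N^{n'}r^{n'}e^{C\zeta n}}{\beta^ne^{-3\epsilon n}}\leq\beta^{-\alpha n}e^{C'\zeta n},
\]
which is exponentially small when $\zeta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
If $G$ is finite, combine Proposition \ref{interval} with Theorem \ref{main}(a). Otherwise we are in case (ii). The proof that $\cH^k(V_\theta F)<\infty$ used Lemma \ref{count} only for $R=R_0$, so it applies for almost all $\theta$. Positivity follows from Proposition \ref{interval}.
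\end{proof}

\section{Examples}

Theorem \ref{plane}(i) applies to every self-similar carpet of dimension greater than 1, whatever squares are retained, and to every system of homotheties whose attractor has dimension greater than 1. The four corner Cantor sets with ratio greater than $1/4$ are examples. These satisfy the open set condition when the ratio is at most $1/2$, so (\ref{box}) also holds for almost all $\theta$. Theorem \ref{plane}(ii) applies to the sets $\{\sum_{n\geq0}\pm\lambda^n\}$ of dimension greater than 1, for any algebraic $\lambda\in\mathbb C$ with $|\lambda|<1$.

The generalised von Koch curves of \cite{FF} are simple arcs satisfying the open set condition, and their rotation group is usually infinite. A segment in such an arc would contain a similar copy of the whole curve, so there is none. By Theorem \ref{main}(b), each of these curves has visible part of positive and finite length from every direction.

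For Theorem \ref{main}(c), take $\rho$ small and consider $C\log(1/\rho)$ equally spaced spheres about the origin in $\R^3$, with radii between $0.6$ and $0.9$. On each sphere place a maximal $3\rho$-separated set, rotated at random and independently. Call the resulting points $a_i$. A given line meeting $B(0,0.55)$ passes within $\rho/4$ of one of them with probability at least $1-\rho^5$, if $C$ is large. A union bound over a net of $O(\rho^{-4})$ lines gives a configuration in which every line meeting $B(0,1/2)$ meets some $B(a_i,\rho/2)$.

For any rotations $O_i$, the maps $x\mapsto\rho O_ix+a_i$ are then strongly separated, and by iteration every line meeting $B(0,1/2)$ meets the attractor. Choose the $O_i$ to be free generators of a free subgroup of $SO(3,\mathbb Q)$. We obtain a totally disconnected set, of dimension slightly above 2, whose visible part from every direction has positive and finite area.

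\end{document}
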